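\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newcommand{\ovl}{\overline}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\allowdisplaybreaks

\title[Stability and self-similarity of shock formation]{Stability and generic self-similarity of shock formation\\ for the multidimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Compressible Euler equations; Shock formation; Self-similar solution; Symmetric hyperbolic system}
\subjclass[2020]{35Q31, 35L67, 35B44}

\begin{document}

\begin{abstract}
We study first singularities of the compressible Euler equations in $d\ge2$ dimensions. We call a singularity a regular shock if the graph of the solution stays $C^2$ up to the blow-up time and turns vertical in only one direction. We prove that the graph then stays $C^\infty$, and that the data leading to a regular shock form an open set. No smallness, approximate symmetry or non-degeneracy is assumed. On an open and dense subset, the shock forms at one point, has H\"older exponent exactly $1/3$, and converges to the stable self-similar Burgers profile. Degenerate profiles with exponent $1/(2n+1)$ occur for every $n$, with finite codimension. These results hold for the fastest wave of any symmetric hyperbolic system, provided that wave is simple and genuinely nonlinear. The proof is based on a weighted energy estimate in hodograph coordinates.
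\end{abstract}

\maketitle

\section{Introduction}
We consider the isentropic Euler equations for an ideal gas in $d\ge2$ space dimensions,
\begin{equation}\label{euler}
\left\{\begin{aligned}
&\partial_t\rho+\nabla\cdot(\rho u)=0,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\tfrac1\gamma\nabla\rho^\gamma=0,
\end{aligned}\right.
\end{equation}
with density $\rho>0$, velocity $u$ and adiabatic index $\gamma>1$. When $d=2$, the specific vorticity $\zeta=(\partial_1u_2-\partial_2u_1)/\rho$ is constant along particle paths.

Su \cite{Su}, following Buckmaster, Shkoller and Vicol \cite{BSV3}, constructed nearly planar data on $\R^2$, with gradient of size $1/\varepsilon$, whose solutions blow up at one point after a time $O(\varepsilon)$. These solutions are bounded in $C^{1/3}$ and may carry vorticity. They are modelled on the self-similar Burgers profile $\ovl W$ defined by
\begin{equation}\label{Wbar}
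Y_1=-(1+|Y'|^2)\ovl W-\ovl W^3,\qquad Y=(Y_1,Y')\in\R\times\R^{d-1}.
\end{equation}
We show that this behaviour is the generic form of a shock, in every regime. We say that a solution forms a \emph{regular shock} if its graph extends to the blow-up time as a $C^2$ surface that is vertical in at most one direction; see Definition \ref{def}.

\begin{theorem}[Rough statement of the main theorem]
\textit{Let $\mathcal S$ be the set of smooth data for \eqref{euler} that lead to a regular shock.
\begin{enumerate}
\item For data in $\mathcal S$ the graph is $C^\infty$ up to the blow-up time. The set $\mathcal S$ is open. On the torus it contains plane simple waves of any amplitude.
\item For an open and dense subset of $\mathcal S$, the solution blows up at a single point, has H\"older exponent exactly $1/3$, and converges after rescaling to $\ovl W$ at the rate $(T-t)^{1/2}$.
\item For every $n\ge1$ there are self-similar point shocks with H\"older exponent exactly $1/(2n+1)$, of codimension at most $(n-1)(d+1)$. When $d=2$ they can have non-zero vorticity.
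\end{enumerate}}
\end{theorem}

In one dimension, shock formation is classical; see John \cite{John}, and Anderson--Chaturvedi--Graham \cite{ACG} for the structure of the singularity in general systems. In several dimensions, Sideris \cite{Sid} proved breakdown, and Alinhac \cite{Al99} described non-degenerate blow-up for quasilinear wave equations. Christodoulou \cite{Chr} and Christodoulou--Miao \cite{CM} treated irrotational fluids. Klainerman--Wang--Yang--Yu \cite{KWYY} recently proved shock formation for all small compactly supported irrotational data in 3D.

With vorticity, Luk--Speck \cite{LS2,LS3} proved the stability of plane simple waves of small amplitude, without a non-degeneracy assumption. Stable point shocks near a Burgers profile were obtained in \cite{BSV2,BSV3,BSV4,Su}. Shkoller--Vicol \cite{SV} and Abbrescia--Speck \cite{AS1,AS2} followed nearly planar solutions past the first singular time. Each of these results concerns a particular family of data. Part (1) above applies to every regular shock, whatever its size and geometry and however long it takes to form.

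The closest predecessors of parts (2) and (3) are in one dimension or under symmetry. Chen--Hu--Shen \cite{CHS} proved that $C^{1/3}$ cusps are generic for the 1D isentropic equations. Buckmaster--Iyer \cite{BI} constructed $C^{1/5}$ shocks in azimuthal symmetry. Neal--Shkoller--Vicol \cite{NSV} constructed $C^{1/(2n+1)}$ shocks in 1D on manifolds of codimension $2n-2$. For the Burgers profiles themselves see Collot--Ghoul--Masmoudi \cite{CGM}.

Our proof uses only that the system is symmetric hyperbolic and that its fastest wave is simple and genuinely nonlinear. It therefore covers the full Euler equations as well. Part (1) also applies to fast waves in ideal magnetohydrodynamics. The earlier results that we know for such systems concern solutions that are planar near the shock \cite{ACY}, or equations with a special wave or transport structure \cite{Sp1,Sp2}.

We use no eikonal function in the energy estimate. We parametrize the graph by $y=x_1-w(v)$, where $v$ is the unknown and $w$ is a suitable scalar function. In this coordinate, the good unknown of the linearized equation controls both the solution and the parametrization, with no loss of derivatives. An exponential weight in $y$ then absorbs all commutators. Consequently the $H^N$ energy blows up at a rate independent of $N$, and integration in time bounds the lower derivatives.

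Several ingredients come from earlier work. Viewing blow-up as the folding of a smooth parametrization is Alinhac's geometric blow-up \cite{Al95}, where local examples for multidimensional systems are built in the analytic category. The good unknown is also due to Alinhac \cite{Al89}. Coordinates of hodograph type were used for shock fronts by Majda--Thomann \cite{MT} and Francheteau--M\'etivier \cite{FM}. A singular top-order energy followed by a descent is the scheme of Christodoulou \cite{Chr}. For parts (2) and (3) we perturb the shock by Lax's progressive waves \cite{Lax}.

We stop at the first singular time, and we do not treat intermediate wave speeds. We do not claim that every gradient blow-up is a regular shock. In particular, we recover the rough form of Su's theorem, with stronger conclusions, but we do not check Definition \ref{def} for every datum in the explicit class of \cite{Su}. Codimension is meant in the topological sense of Theorem \ref{thm:all}.

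\section{Preliminaries}
\subsection{Symmetric hyperbolic form}
Let $\Omega$ be $\R^d$ or a flat torus $\mathbb T^d$. We study
\begin{equation}\label{sys}
A^0(v)\partial_tv+\sum_{i=1}^dA^i(v)\partial_iv=0,\qquad v\in\mathcal O\subset\R^m,
\end{equation}
where $\mathcal O$ is open, the matrices are smooth and symmetric, and $A^0>0$. Put $A(v,\xi)=\sum\xi_iA^i(v)$. Let $\lambda(v,\xi)$ be the largest eigenvalue of $A(v,\xi)$ relative to $A^0(v)$, with eigenvector $r$ normalized by $r\cdot A^0r=1$. We call $(v,\xi)$ \emph{admissible} if $\lambda$ is simple there and $\nabla_v\lambda\cdot r\ne0$.

With $\alpha=\frac{\gamma-1}2$, $\sigma=\rho^\alpha/\alpha$ and $v=(u,\sigma)$, the Euler equations become
\begin{equation}\label{eulersym}
\partial_tu+u\cdot\nabla u+\alpha\sigma\nabla\sigma=0,\qquad \partial_t\sigma+u\cdot\nabla\sigma+\alpha\sigma\nabla\cdot u=0.
\end{equation}
Here $\lambda=u\cdot\xi+\alpha\sigma|\xi|$ and $r$ is parallel to $(\xi/|\xi|,1)$. Every pair with $\sigma>0$ and $\xi\ne0$ is admissible.

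Data take values in a compact subset of $\mathcal O$ and differ from a fixed constant state by an element of $H^\infty(\Omega)$. We give them the $H^\infty$ topology. We use the following standard facts \cite{Kato,Maj}, which hold in both time directions. There is a unique smooth solution. It continues as long as $v$ stays in a compact subset of $\mathcal O$ and $\nabla v$ stays bounded. On compact time intervals it depends continuously on the data in $H^N$, for each $N>d/2+1$. The speed of propagation is finite.

\subsection{Coordinates adapted to the shock}
Write $x=(x_1,x')$ and $z=(y,x')$. The index $j$, when repeated on $A^j$, is summed from $2$ to $d$. Suppose that
\begin{equation}\label{graph}
v(t,X(t,z),x')=V(t,z),\qquad \mu:=X_y>0,\qquad \nu:=(1,-\nabla'X).
\end{equation}
The physical derivatives $\partial_1,\partial_t,\partial_j$ become
$$D_1=\mu^{-1}\partial_y,\qquad D_0=\partial_t-X_tD_1,\qquad D_j=\partial_j-X_jD_1.$$
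After multiplication by $\mu$, the system \eqref{sys} reads
\begin{equation}\label{unf}
\mu\T V+\A V_y=0,\qquad \T=A^0\partial_t+A^j\partial_j,\qquad \A=A(V,\nu)-X_tA^0.
\end{equation}

\begin{definition}\label{def}
Let $v$ be a smooth solution with lifespan $T<\infty$. A \emph{chart} at $x_*\in\Omega$ consists of an orthogonal change of the variable $x$ and $C^2$ maps $X$, $V$, with values in $\R$ and $\mathcal O$, defined on a set $[T-\delta_*,T]\times[y_-,y_+]\times B$. Here $B$ is a closed ball centred at $x_*'$. We require:
\begin{enumerate}
\item[(a)] \eqref{graph} holds for $t<T$, and $X(T,y_-,x'_*)<x_{*,1}<X(T,y_+,x_*')$.
\item[(b)] On the \emph{fibre} $\{(T,y,x'_*):X(T,y,x_*')=x_{*,1}\}$, wherever $\mu=0$, we have $V_y\ne0$.
\item[(c)] At the same points, $(V,\nu)$ is admissible and $X_t=\lambda(V,\nu)$.
\end{enumerate}
The solution forms a \emph{regular shock} if it has a chart at every point. If $\Omega=\R^d$, we also require that outside some ball, $v$ stays in a compact subset of $\mathcal O$ and has bounded derivatives up to order three.
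\end{definition}

The fibre is a point or a segment. Either $\mu$ vanishes on all of it, or it is a single point with $\mu>0$. In the first case $x_*$ is called \emph{singular}. Since $\partial_1v=V_y/\mu$, this means exactly that $\nabla v$ is unbounded near $(T,x_*)$.

For the Euler equations the definition is purely geometric.

\begin{lemma}
For \eqref{eulersym}, conditions (a) and (b) imply (c), possibly after reflecting $x_1$ and $y$.
\end{lemma}
\begin{proof}
Where $\mu=0$ we have $\A V_y=0$. So $X_t$ equals $u\cdot\nu$ or $u\cdot\nu\pm\alpha\sigma|\nu|$, with the same choice along the whole fibre. The reflection exchanges the two signs.

Suppose that $X_t=u\cdot\nu$ at such a point. Then $\sigma_y=0$ and $\nu\cdot u_y=0$ there, so the part of $u_y$ orthogonal to $\nu$ is non-zero. Projecting the momentum equation orthogonally to $\nu$ gives $u\cdot\nu-X_t=\mu g_0$ nearby, with $g_0\in C^1$. Conservation of mass becomes
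$$\partial_t(\rho\mu)+\partial_y(\rho\mu g_0)+\nabla'\cdot(\rho\mu u')=0.$$
This is a continuity equation with a $C^1$ velocity field. Hence $\rho\mu$ cannot reach zero, a contradiction.
\end{proof}

Wherever $\lambda$ is simple and $r\cdot A^0V_y\neq0$, the scalar product of \eqref{unf} with $r$ gives
\begin{equation}\label{speed}
X_t=\lambda(V,\nu)+\mu g,\qquad g=\frac{r\cdot\T V}{r\cdot A^0V_y}.
\end{equation}

\begin{lemma}[Hodograph charts]\label{normal}
At a singular point there is a chart in which
\begin{equation}\label{gauge}
X=y+w(V)
\end{equation}
for a smooth function $w$ on $\mathcal O$, and which has the following properties. On the whole chart, $(V,\nu)$ is admissible, $r\cdot A^0V_y\ne0$ and $\mu_t<0$. There are $y_-<y_-'<y_+'<y_+$ such that the fibre lies in $\{y_-'<y<y_+'\}$, and $\mu>0$ on the \emph{collars} $\{y\le y_-'\}$ and $\{y\ge y'_+\}$. The image of the chart can be taken in any neighbourhood of $(T,x_*)$.
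\end{lemma}
\begin{proof}
Start from any chart. The function $\mu(T,\cdot)\ge0$ vanishes on the fibre, so $\nabla_z\mu=0$ there. Hence $\nu_y=0$, and $\nu$ equals a constant $\nu_*$ on the fibre. By \eqref{unf}, $V_y$ is a non-zero multiple of $r$ on the fibre. Thus \eqref{speed} holds nearby with $g\in C^1$. Differentiating it in $y$ gives
\begin{equation}\label{mut}
\mu_t=\nabla_v\lambda(V,\nu)\cdot V_y\qquad\text{on the fibre.}
\end{equation}
This is non-zero by admissibility. It is negative because $\mu>0$ for $t<T$.

Let $w=\lambda(\cdot,\nu_*)$ near the values taken by $V$ on the fibre. There, $\partial_y(X-w(V))=-\mu_t>0$. So we may use $X-w(V)$ as the new variable $y$ near the fibre. On the fibre this multiplies $V_y$ and $\mu_t$ by a positive factor, and the stated strict inequalities hold nearby by continuity. Finally, $\mu(T,\cdot,x_*')$ is positive at points arbitrarily close to each end of the fibre. We place the collars around such points and shrink $B$ and $\delta_*$.
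\end{proof}

We call these charts \emph{singular}. At a non-singular point we use the \emph{flat} chart $w=0$, $X=y$, $V=v$, with arbitrary collars. In both cases, inserting \eqref{gauge} into \eqref{unf} gives a first-order system for $V$ alone, which we write as $P(V)=0$. With $w'=\nabla w(V)$, we have
\begin{equation}\label{mu}
\mu=1+w'V_y,\qquad \mu\,(1-w'\partial_1v)=1.
\end{equation}

\subsection{Self-similar Burgers profiles}
Fix integers $n_1,\dots,n_d\ge1$, and give the $i$-th variable the weight $a_i=1/(2n_i)$. A \emph{type} is a polynomial $p$ on $\R^d$ that is positive away from $0$ and whose monomials all have weight $1$. Its profile $W_p$ is the smooth function defined by
\begin{equation}\label{Wp}
Y_1=-W_p+\int_0^{-W_p}p(\theta,Y')\,d\theta .
\end{equation}
It solves the self-similar Burgers equation
$$-a_1W+\big((1+a_1)Y_1+W\big)\partial_1W+\sum_{j\ge2}a_jY_j\partial_jW=0.$$
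For $p=3\theta^2+|Y'|^2$ we obtain the profile $\ovl W$ of \eqref{Wbar}.

\begin{definition}
A regular shock is a \emph{point shock of type $p$} if it has exactly one singular point, with a smooth chart of the following kind. After a translation the fibre is $(T,0)$, we have $\mu_t(T,0)=-1$, and the Taylor series of $\mu(T,\cdot)$ at $0$ is $p$ plus monomials of weight greater than $1$. The shock is \emph{non-degenerate} if $p$ is a positive definite quadratic form.
\end{definition}

The condition $\mu_t(T,0)=-1$ is achieved by dilating $y$. In the non-degenerate case, a shear $y\mapsto y+c\cdot x'$ brings $p$ to the form $3\ell^2\theta^2+|SY'|^2$, with $\ell>0$ and $S$ invertible. Then $W_p(Y)=\ell^{-1}\ovl W(\ell Y_1,SY')$.

\section{Main result}
Let $\mathcal S$ be the set of data for \eqref{sys} whose solution forms a regular shock.

\begin{theorem}[Regularity and stability]\label{thm:open}\
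\begin{enumerate}
\item For data in $\mathcal S$ there is a $C^\infty$ chart at every point. The solution extends smoothly to $t=T$ away from the singular points, and
$$\frac c{T-t}\le\|\nabla v(t)\|_{L^\infty}\le\frac C{T-t}\qquad\text{for $t$ near $T$}.$$
\item For each $\bar v_0\in\mathcal S$ there is an $N$ such that all smooth data close enough to $\bar v_0$ in $H^N$ belong to $\mathcal S$. The blow-up time is continuous on $\mathcal S$.
\item On $\mathbb T^d$, the set $\mathcal S$ contains every non-constant simple wave $v_0(x_1)$ of the family $\lambda$ along which $(v_0,e_1)$ is admissible.
\end{enumerate}
\end{theorem}

\begin{theorem}[The generic shock]\label{thm:gen}
The data that lead to a non-degenerate point shock form an open and dense subset of $\mathcal S$.
\end{theorem}

\begin{theorem}[Description of point shocks]\label{thm:desc}
Consider a point shock of type $p$ at the origin. Put $\tau=T-t$, $f(t,x')=X(t,0,x')$ and $v^\flat(t,x')=V(t,0,x')$. Let $\nu_*=\nu(T,0)$, and let $r_*$ be the multiple of $r$ at this point with $\nabla_v\lambda\cdot r_*=1$.
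\begin{enumerate}
\item \emph{Speed and direction.} Along $\xi(t)=(f(t,0),0)$ we have $\tau\nabla v(t,\xi(t))\to-r_*\otimes\nu_*$. The tangential derivatives $(\partial_j+X_j\partial_1)v$ stay bounded.
\item \emph{H\"older continuity.} $v$ is bounded in $C^{1/(2n_1+1)}$ up to time $T$, and $v(T)$ lies in no H\"older class with a larger exponent.
\item \emph{Profile.} Set $x_j=\tau^{a_j}Y_j$ for $j\ge2$, and $x_1=f(t,x')+\tau^{1+a_1}Y_1$. Then
$$\tau^{-a_1}\big(v(t,x)-v^\flat(t,x')\big)=W_p(Y)\,r_*+O(\tau^{1/n_0})$$
in $C^k$ on compact sets of $Y$, for every $k$. Here $n_0=\operatorname{lcm}(2n_1,\dots,2n_d)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[All types occur]\label{thm:all}
Suppose that $(v,e_1)$ is admissible for some $v$.
\begin{enumerate}
\item Every type $p$ is realized by a point shock, up to a dilation of each variable, both on $\mathbb T^d$ and on $\R^d$. On $\R^d$, for every small $\varepsilon$, the data can be taken constant outside a compact set, with $\|\nabla v_0\|_{L^\infty}\sim1/\varepsilon$ and lifespan $\varepsilon$.
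\item For the 2D Euler equations, the specific vorticity near the singular point can be made as close as we wish to any prescribed number.
\item For each $n$ there is a smooth family of data on $\mathbb T^d$, with $(n-1)(d+1)$ parameters, that has the following property. Every translate of the family by a sufficiently small smooth function contains a datum leading to a point shock with weights $(\frac1{2n},\frac12,\dots,\frac12)$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:open} passes to any invariant class of data, such as divergence-free magnetic fields. The perturbations used for Theorems \ref{thm:gen} and \ref{thm:all} are not shown to respect such a constraint.

\section{Bootstrap argument}\label{sec:boot}
\subsection{Bootstrap assumption}
Fix a solution $\bar v$ that forms a regular shock at time $T$. Bars denote the quantities attached to it. At each $x\in\Omega$ take a singular or flat chart. Write $\varrho$ for the radius of $B$, and put
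$$Q=[y_-,y_+]\times B,\qquad Q'=[y_-',y_+']\times\tfrac12B.$$
By the intermediate value theorem, $x$ has a neighbourhood that is covered by the interior of $Q'$ under every continuous map $z\mapsto(X(z),x')$ with $X$ close to $\bar X(T,\cdot)$. We select finitely many charts for which these neighbourhoods cover $\Omega$. On $\R^d$ we cover the far field by translates of one flat chart; all constants are uniform over these. We call the resulting family the \emph{atlas}.

Put $t_0=T-2\delta$. For $t_1\in[T-\delta,T+\delta]$, define in each chart the convex set
$$\mathsf D(t_1)=\big\{t_0\le t\le t_1,\ \ y_-+K(t-t_0)\le y\le y_+-K(t-t_0),\ \ |x'-x_*'|\le\varrho-K(t-t_0)\big\}.$$
Let $v$ be a smooth solution with lifespan $T_*>t_1$. The bootstrap assumption is that, in each chart, there is a smooth $V$ on $\mathsf D(t_1)$ such that
\begin{equation}\tag{B}\label{B}
V(t,z)=v\big(t,y+w(V(t,z)),x'\big),\qquad |\partial^\beta V(t,z)-\partial^\beta\bar V(T,z)|\le\varepsilon_0\quad(|\beta|\le2).
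\end{equation}
Here $\partial^\beta$ is a derivative in $(t,z)$.

The constants are chosen in the following order. First, $\varepsilon_0$ is so small that \eqref{B} keeps $V$ in a compact subset of $\mathcal O$ and preserves the covering property. In singular charts we also require that it keeps $(V,\nu)$ in a compact set of admissible pairs and gives
\begin{equation}\label{struct}
|r\cdot A^0V_y|\ge c,\qquad \mu_t\le-c,\qquad \mu\ge c\ \text{ on the collars}.
\end{equation}
Next, $K$ is a large constant fixed in Lemma \ref{weighted}. Finally, $\delta$ is so small that
$$6K\delta\le\min\big(y_-'-y_-,\ y_+-y_+',\ \varrho/2\big),$$
and that $\bar V$ satisfies \eqref{B} with $\varepsilon_0/4$ for $t_0\le t<T$. We may decrease $\delta$ later.

Note that $\mathsf D(t_1)$ contains $[t_0,t_1]\times Q'$. By \eqref{mu}, $\mu$ cannot vanish on $\mathsf D(t_1)$, so it is positive there.

\subsection{Bootstrap procedure}
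Section \ref{sec:energy} bounds all derivatives of $V$ under \eqref{B} and the inequality
\begin{equation}\label{lower}
\mu\ge c_*(t_1-t)\qquad\text{on }\mathsf D(t_1).
\end{equation}
Section \ref{sec:close} derives \eqref{lower} from \eqref{B}, and then replaces $\varepsilon_0$ by $\varepsilon_0/2$.

\section{Energy estimate}\label{sec:energy}
In this section we work in one chart, write $\mathsf D=\mathsf D(t_1)$, and assume \eqref{B} and \eqref{lower}. Constants do not depend on $t_1$.

\subsection{The good unknown}
Let $L=P'(V)$ be the linearization of $P$ at $V$. To a function $e$ we associate
$$G=e-(w'e)\,\frac{V_y}{\mu}.$$

\begin{lemma}\label{good}
There is a bounded matrix $\mathcal B$ such that
\begin{equation}\label{lin}
Le=\mu\T G+\A G_y+\mathcal BG.
\end{equation}
Moreover,
\begin{equation}\label{key}
|e|\le C|G|,\qquad \A G\cdot G\le-c|e|^2+C\mu|G|^2.
\end{equation}
\end{lemma}
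\begin{proof}
Vary $V$ by $e$. Then $X$ varies by $\chi=w'e$, and for $0\le a\le d$ the variation of $D_aV$ is
$$D_ae-(D_a\chi)D_1V=D_aG+\chi D_1D_aV.$$
Hence the variation of $\sum_a A^aD_aV$ is
$$\sum_aA^aD_aG+\sum_a(G\cdot\nabla_vA^a)D_aV+\chi D_1\Big(\sum_aA^aD_aV\Big).$$
The last term vanishes because $V$ is a solution. Multiplying by $\mu$ gives \eqref{lin}, since each $\mu D_aV$ is bounded.

In a flat chart, $G=e$ and $\mu=1$, so \eqref{key} is trivial. In a singular chart, put
$$\A_0=A(V,\nu)-\lambda A^0,\qquad \Pi G=G-(r\cdot A^0G)r.$$
Since $\lambda$ is simple and is the largest eigenvalue, $\A_0G\cdot G\le-c|\Pi G|^2$. By \eqref{speed}, $\A=\A_0-\mu gA^0$. Therefore
\begin{equation}\label{pol}
\A G\cdot G\le-c|\Pi G|^2+C\mu|G|^2,\qquad |\Pi V_y|\le C|\A_0V_y|\le C\mu,
\end{equation}
where the last step uses \eqref{unf}.

Write $G=G^\perp+\ell V_y$ with $\ell=(r\cdot A^0G)/(r\cdot A^0V_y)$. Then $G^\perp=\Pi G-\ell\,\Pi V_y$. By \eqref{mu} we have $w'G=w'e/\mu$, and so
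$$e=G+(w'G)V_y=G^\perp+(w'G^\perp+\ell\mu)V_y.$$
It follows that $|e|\le C(|\Pi G|+\mu|G|)$. Together with \eqref{pol}, this proves \eqref{key}.
\end{proof}

\subsection{The weighted estimate}
\begin{lemma}\label{weighted}
There are an integer $m_0\ge1$ and a constant $C_2$ with the following property. For $\Lambda\ge1$, put
$$\varpi=(t_1-t)^{m_0}\exp\big(-C_2\Lambda t+\Lambda\min(y,y_+')\big).$$
Then every smooth $e$ satisfies
\begin{equation}\label{carl}
c\Lambda\int_{\mathsf D}\varpi|e|^2\le C\int_{\mathsf D\cap\{t=t_0\}}\varpi|e|^2+\int_{\mathsf D}\varpi|Le|^2.
\end{equation}
The constants $m_0,C_2,c,C$ are independent of $\Lambda$.
\end{lemma}
\begin{proof}
By \eqref{lin} and symmetry, the field $F=(\mu A^0G\cdot G,\ \A G\cdot G,\ \mu A^jG\cdot G)$ satisfies
$$\operatorname{div}_{t,y,x'}F\le C_1|G|^2+|Le|^2,$$
where $C_1$ depends only on the $C^2$ bound in \eqref{B}.

For $K$ large, the outward flux of $F$ through the lateral faces of $\mathsf D$ is non-negative. Indeed, up to positive factors it equals:
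\begin{itemize}
\item $\mu\big(KA^0+A(V,(0,n'))\big)G\cdot G$ on the face in $x'$, where $|n'|=1$;
\item $(K\mu A^0-\A)G\cdot G$ on the face near $y_-$, where we use \eqref{key};
\item $(K\mu A^0+\A)G\cdot G$ on the face near $y_+$, which lies in a collar, so that $\mu\ge c$.
\end{itemize}
This fixes $K$, independently of $\delta$ and $c_*$. Multiplying by $\varpi$ and integrating, we obtain
\begin{multline*}
\int_{\mathsf D}\varpi\Big[\Big(\frac{m_0}{t_1-t}+C_2\Lambda\Big)\mu A^0G\cdot G-\Lambda\mathbf 1_{y<y_+'}\A G\cdot G\Big]\\
\le\int_{\mathsf D\cap\{t=t_0\}}\varpi\mu A^0G\cdot G+\int_{\mathsf D}\varpi\big(C_1|G|^2+|Le|^2\big).
\end{multline*}
By \eqref{lower} we can fix $m_0$ so that the term containing it absorbs $C_1|G|^2$. For $C_2$ large, the rest of the bracket is at least $c\Lambda|e|^2$. For $y<y_+'$ this follows from the second inequality in \eqref{key}. For $y\ge y_+'$ it follows from the first, since $\mu\ge c$ there. Finally, at $t=t_0$ we have $\mu\ge c_*\delta$, so $|G|\le C|e|$.
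\end{proof}

\subsection{Higher order estimates}
\begin{proposition}\label{high}
Let $k\ge2$ and $N=k+m_0+d+2$. Then $\|V\|_{C^k(\mathsf D(t_1))}$ is bounded in terms of $k$, the chart, $\delta$, $c_*$ and $\|V\|_{C^N(\mathsf D(T-\delta))}$.
\end{proposition}
\begin{proof}
For $1\le|\beta|\le N$, differentiating $P(V)=0$ gives $L\partial^\beta V=R_\beta$. The expression $P(V)$ is a smooth function of $(V,\partial V)$. Hence $R_\beta$ is a sum of terms
$$(\text{bounded coefficient})\times\partial^{\beta_1}\Psi\cdots\partial^{\beta_i}\Psi,\qquad \Psi=(\partial V,\partial^2V),\qquad |\beta_1|+\dots+|\beta_i|\le N-2,$$
with $i\ge2$. By \eqref{B}, $\Psi$ is bounded.

For $s\in[t_0,t_1]$ and $\bar y\in[y_-,y_+']$, let $\mathsf D_{s,\bar y}=\mathsf D\cap\{t<s,\ y>\bar y\}$. We claim that
\begin{equation}\label{moser}
\int_{\mathsf D_{s,\bar y}}|R_\beta|^2\le C_N+C_N\sum_{1\le|\beta'|\le N}\int_{\mathsf D_{s,\bar y}}|\partial^{\beta'}V|^2.
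\end{equation}
If $s\ge T-\delta$, the domain is convex and contains a ball of fixed radius, so this follows from \eqref{A1}. If $s<T-\delta$, it follows from the assumed $C^N$ bound.

The weight $\varpi$ is a product of two factors. The first decreases in $t$ and vanishes at $t_1$. The second is non-decreasing in $y$ and constant for $y\ge y_+'$. So $\varpi$ is the integral of the indicator functions of the sets $\mathsf D_{s,\bar y}$ against a finite positive measure. Integrating \eqref{moser} against this measure gives
$$\int_{\mathsf D}\varpi|R_\beta|^2\le C_{N,\Lambda}+C_N\sum_{1\le|\beta'|\le N}\int_{\mathsf D}\varpi|\partial^{\beta'}V|^2,$$
with $C_N$ independent of $\Lambda$.

Now apply \eqref{carl} to $e=\partial^\beta V$, sum over $\beta$, and take $\Lambda$ large in terms of $C_N$. All the integrals are finite because $t_1<T_*$. Absorbing the last sum, we find
$$\sum_{|\beta|\le N}\int_{\mathsf D}(t_1-t)^{m_0}|\partial^\beta V|^2\le C.$$
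The exponent $m_0$ does not depend on $N$.

If $(t,z)\in\mathsf D$, then $[t_0,t]\times\{z\}\subset\mathsf D$. For $|\beta|\le N-m_0-1$, Taylor's formula in time gives
$$|\partial^\beta V(t,z)|^2\le C+C\int_{t_0}^t(t_1-s)^{m_0}|\partial_t^{m_0+1}\partial^\beta V(s,z)|^2\,ds.$$
Thus $V$ is bounded in $H^{N-m_0-1}(\mathsf D)$, which embeds in $C^k(\mathsf D)$.
\end{proof}

\section{Closure of bootstrap argument}\label{sec:close}
We first apply Proposition \ref{high} to $\bar v$ itself. For $t<T$ the function $\bar V$ is smooth, by \eqref{mu} and the implicit function theorem. In singular charts, \eqref{struct} gives $\bar\mu\ge c(T-t)$, so \eqref{lower} holds. Letting $t_1\uparrow T$, we conclude that
\begin{equation}\label{smooth}
\bar V\in C^\infty(\mathsf D(T))\quad\text{in every chart}.
\end{equation}

\begin{proposition}\label{stab}
There is an $N$ such that the following holds for all smooth data $v_0$ close to $\bar v_0$ in $H^N$.
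\begin{enumerate}
\item We have $T-\delta<T_*<T+\delta$. In each chart, \eqref{B} holds up to $T_*$, and $V$ extends smoothly to $\mathsf D(T_*)$.
\item For $t_0\le t<T_*$ we have $\|\nabla v(t)\|_{L^\infty}\le C/(T_*-t)$, with a uniform constant.
\item For each $l$, the norm $\|V\|_{C^l(\mathsf D(T_*))}$ is bounded in terms of a Sobolev norm of $v_0$ whose order depends only on $l$ and $\bar v$.
\item The map $v_0\mapsto(T_*,V(T_*,\cdot))$ is continuous into $\R\times C^\infty(Q')$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose \eqref{B} holds up to a time $t_1<T_*$. In a singular chart, $\mu(t_1,\cdot)>0$ and $\mu_t\le-c$ on $Q'$. Hence $\mu\ge c(t_1-t)$ on $[t_0,t_1]\times Q'$. The images of the boxes $Q'$ cover $\Omega$, so
\begin{equation}\label{typeI}
\|\nabla v(t)\|_{L^\infty}\le\frac{C}{t_1-t},\qquad t_0\le t<t_1.
\end{equation}
By \eqref{mu}, $\mu\ge(1+C\|\nabla v\|_{L^\infty})^{-1}$. So \eqref{lower} holds on all of $\mathsf D(t_1)$, with a uniform $c_*$.

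Let $N_3$ be the order required by Proposition \ref{high} for $k=3$, and let $0<\varepsilon<\delta$. Take $v_0$ close enough to $\bar v_0$ in a fixed Sobolev norm. By continuous dependence and the implicit function theorem, $V$ then exists on $\mathsf D(T-\varepsilon)$ and is $\varepsilon$-close to $\bar V$ in $C^{N_3}$ there. Proposition \ref{high} gives $\|V\|_{C^3(\mathsf D(t_1))}\le C$, with $C$ independent of $\varepsilon$.

Since $T$ is the lifespan of $\bar v$, some chart contains a zero $z_*\in Q'$ of $\bar\mu(T,\cdot)$. There $\mu(T-\varepsilon,z_*)\le C\varepsilon$ and $\mu_t\le-c$. Hence $t_1\le T+C\varepsilon$. Using the $C^3$ bound between $T-\varepsilon$ and $t_1$, we obtain on $\mathsf D(t_1)$
$$|\partial^\beta V(t,z)-\partial^\beta\bar V(T,z)|\le\tfrac14\varepsilon_0+C\varepsilon\qquad(|\beta|\le2).$$
For small $\varepsilon$, this improves \eqref{B} and gives $t_1\le T+\delta/2$.

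As long as $t_1<T_*$, \eqref{mu} and the implicit function theorem allow us to continue $V$. So \eqref{B} holds for all $t_1<T_*$. Statements (1)--(3) now follow from \eqref{typeI} and Proposition \ref{high}.

For (4), the lifespan is lower semicontinuous by continuous dependence. By the continuation criterion, $\mu(T_*,\cdot)$ vanishes somewhere in an inner box $Q'$. So $\mu$ is small there shortly before $T_*$, and the same is true for nearby solutions. Since $\mu_t\le-c$, the lifespan is also upper semicontinuous. The continuity of $V(T_*,\cdot)$ follows from continuous dependence before $T_*$ and the uniform bounds (3).
\end{proof}

\section{Modulation of the shock}\label{sec:mod}
We now perturb $\bar v$ so as to prescribe the shape of $\mu$ at the blow-up time. Fix a singular point $x_*$. Choose the atlas so that the images of all charts except the one at $x_*$ avoid a neighbourhood of $x_*$. By translating $x'$ and adding a constant to $w$, we can make $z=0$ any given point of the fibre. In each singular chart put $\kappa(z)=-\bar\mu_t(T,z)>0$.

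\subsection{Progressive waves}
By \eqref{smooth}, the operator $L=P'(\bar V)$ has smooth coefficients up to $t=T$.

\begin{lemma}\label{wkb}
After decreasing $\delta$, there is a neighbourhood $Q''$ of $z=0$ with the following property. Let $\varphi\in C_c^\infty(Q'')$, and let $b\in C_c^\infty(\R)$ have vanishing moments of orders $0,\dots,J$. Then there are smooth functions $E_h$ on $\mathsf D(T)$, for $0<h\le1$, such that
$$\|E_h\|_{C^l}\le C_lh^{1-l},\qquad |LE_h|\le Ch^{J+1},$$
$$\partial_y(w'E_h)(T,z)=\varphi(z)b(y/h)+h\,\mathcal R_h(y/h,x').$$
Here $\mathcal R_h$ is bounded in every $C^k$. By the choice of $Q''$ and $\delta$, the supports can be confined to any given neighbourhood of $z=0$, independently of $J$.
\end{lemma}
\begin{proof}
We drop the bars. Let $\mathsf M(\vartheta)$ be the principal symbol of $L$ at the covector $\vartheta=(\vartheta_0,\vartheta_1,\vartheta')$. For $t<T$, \eqref{lin} gives
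$$\mathsf M(\vartheta)e=\mathsf M_0(\vartheta)\Big(e-(w'e)\frac{V_y}\mu\Big),\qquad
\mathsf M_0(\vartheta)=(\mu\vartheta_0-\vartheta_1X_t)A^0+A\big(V,\vartheta_1\nu+\mu(0,\vartheta')\big).$$
The map in the large parentheses has determinant $1/\mu$, by \eqref{mu}.

Let $(t,z)$ be near $(T,0)$ and let $\vartheta$ range in a compact subset of $\{\vartheta_1>0\}$. By \eqref{speed} and the homogeneity of $\lambda$, the largest eigenvalue of $\mathsf M_0$ relative to $A^0$ is $\mu(\vartheta_0+H)$, where $H(t,z,\vartheta_1,\vartheta')$ is smooth. The other eigenvalues stay away from zero. Hence, up to and including $t=T$,
$$\det\mathsf M(\vartheta)=(\vartheta_0+H)\times(\text{a smooth non-vanishing function}).$$
So $L$ has a simple characteristic even where $\mu=0$.

Solve $\psi_t+H(t,z,\nabla_z\psi)=0$ with $\psi(T,z)=y$ near $(T,0)$. The matrix $\mathsf M(d\psi)$ has a one-dimensional kernel and cokernel, spanned by smooth vectors $\mathsf r$ and $\mathsf l$. Since the root is simple, $\mathsf l\cdot\partial_{\vartheta_0}\mathsf M\,\mathsf r\ne0$.

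We also have $w'\mathsf r\ne0$ at $(T,0)$. Otherwise $0=\mathsf M(d\psi)\mathsf r=\A\mathsf r$ there, so $\mathsf r$ would be parallel to $V_y$. This is impossible because $w'V_y=-1$.

Put $b_{-1}=b$, and let $b_i$ be the compactly supported primitive of $b_{i-1}$ for $0\le i\le J$. Following \cite{Lax}, set
$$E_h=\sum_{i=0}^Jh^{i+1}b_i(\psi/h)\,e_i,\qquad \mathsf M(d\psi)e_0=0,\qquad \mathsf M(d\psi)e_i=-Le_{i-1}.$$
Then $LE_h=h^{J+1}b_J(\psi/h)Le_J$.

The recursion determines $e_i$ up to a multiple $\ell_i\mathsf r$. The solvability condition $\mathsf l\cdot Le_i=0$ is a transport equation for $\ell_i$. Its vector field is independent of $i$ and has a non-zero $\partial_t$ component. We solve it backward from $t=T$, with $\ell_0(T)=\varphi/(w'\mathsf r)$ and $\ell_i(T)=0$ for $i\ge1$. All the stated properties follow.
\end{proof}

We choose the supports inside the interior of $Q'$, and so that their images avoid the other charts.

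\subsection{The perturbed solutions}
Fix a type $p$, and let $k=\max_i2n_i$. Let $\mathcal M$ be the span of the monomials in $Z=(\theta,x')$ whose weights lie in $(0,1]$. Take cutoffs $\chi_1(\theta)$ and $\chi_2(x')$, with values in $[0,1]$ and equal to $1$ near $0$, such that $\{0\}\times\operatorname{supp}\chi_2\subset Q''$. Let $M$ be a large integer.

For $q\in\mathcal M$, the function $\chi_1\chi_2\,(p+q-1)$ is a linear combination of products $\theta^i\chi_1(\theta)\cdot(x')^\beta\chi_2(x')$. To each $\theta^i\chi_1$ we add a function, supported in $[R,2R]$ and of size $O(1/R)$, that cancels its moments of orders $0,\dots,M$. Such a function is a linear combination of $R^{-l-1}\phi_l(\theta/R)$, where the $\phi_l\in C_c^\infty(1,2)$ are dual to the monomials $\theta^l$. Call the result $\Gamma_q(Z)$. It is compactly supported and affine in $q$. For $R$ large,
\begin{equation}\label{Gamma}
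\Gamma_q=p+q-1\ \text{ near }0,\qquad \Gamma_0>-1\ \text{ away from }0.
\end{equation}

Apply Lemma \ref{wkb}, with $J=M$, to each of these products multiplied by $\kappa$. Adding the results gives functions $E_h$ for which $\partial_y(w'E_h)(T,\cdot)$ has leading term $\kappa(z)\Gamma_q(y/h,x')$. Put
$$\eta=h^M,\qquad V^h=\bar V+\eta E_h.$$
For $T-t\gg\eta$, the pair $(y+w(V^h),V^h)$ is the graph of a function $v^h$, which we extend by $\bar v$ outside the chart. In the other charts, $V^h=\bar V$.

Let $v$ be the exact solution with $v(t_0)=v^h(t_0)$. Solving backward to $t=0$, we see that $v_0\to\bar v_0$ in $H^N$ as $h\to0$, for any large $N<M$. So Proposition \ref{stab} applies to $v$.

\begin{lemma}\label{shape}
Let $M$ be large, $h$ small and $|q|\le1$. Then $s=T-T_*$ satisfies $0<s\le C\eta$. In the inner box of the chart at $x_*$,
\begin{equation}\label{shapeeq}
\mu(T_*,z)=\bar\mu(T,z)+\kappa(z)\big(s+\eta\,\Gamma_q^h(y/h,x')\big),\qquad \|\Gamma^h_q-\Gamma_q\|_{C^k}\le Ch,
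\end{equation}
and $\Gamma_q^h\in C^k$ depends continuously on $q$. In the inner boxes of the other singular charts,
\begin{equation}\label{others}
\mu(T_*,z)\ge\kappa(z)\big(s-C\eta^{4/3}\big).
\end{equation}
\end{lemma}
\begin{proof}
Since $\|E_h\|_{C^1}\le C$, we have $|P(V^h)|\le C\eta h^{M+1}+C\eta^2\le C\eta^2$. Put $T'=\min(T,T_*)$. Let $\tau=\eta^{\varsigma}$, with $\varsigma\in(0,1)$ to be fixed.

For $t\le T'-\tau$ we have $\mu^h\ge c(T-t)-C\eta\ge\frac c2(T-t)$. So both $v$ and $v^h$ have gradients bounded by $C/(T'-t)$, with a constant independent of $M$ once $h$ is small. Also, $v^h$ solves \eqref{sys} up to the error $P(V^h)/\mu^h$, whose $L^2(dx)$ norm is at most $C\eta^2(T-t)^{-1/2}$. The usual $L^2$ estimate for the difference of two solutions gives
$$\|v(t)-v^h(t)\|_{L^2}\le C\eta^2\tau^{-C_3},\qquad t_0\le t\le T'-\tau,$$
where $C_3\ge1$ is independent of $M$.

Let $z\in Q'$ and $x=(X(t,z),x')$. Because $\mu^h\ge c$ on the collars, $x$ lies in the image of the chart of $v^h$. Its coordinate there is $\tilde y=x_1-w(v^h(t,x))$, whereas $y=x_1-w(v(t,x))$. Since $V^h$ is uniformly Lipschitz,
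$$|V(t,z)-V^h(t,z)|\le C|v(t,x)-v^h(t,x)|.$$
Moreover, $dz=dx/\mu\le C\,dx/\tau$. With $\varsigma=1/(2C_3+1)$ we obtain
$$\|V-V^h\|_{L^2([t_0,T'-\tau]\times Q')}\le C\eta^{3/2}.$$

Let $k_1=\lceil2/\varsigma\rceil$. For any given $l$, both $V$ and $V^h$ are bounded in $C^l$ up to time $T'$ when $M$ is large, by Proposition \ref{stab}(3). Taking $l$ large and using \eqref{A2}, we bound $V-V^h$ by $C\eta^{4/3}$ in $C^{k+k_1+1}$ up to time $T'-\tau$. Taylor's formula of order $k_1$ on the remaining time interval, where $\tau^{k_1}\le\eta^2$, gives
$$\|V-V^h\|_{C^{k+1}([t_0,T']\times Q')}\le C\eta^{4/3}.$$
For $M$ large, it follows that
\begin{equation}\label{muexp}
\mu=\bar\mu+\eta\,\partial_y(w'E_h)+O(\eta^{4/3})\qquad\text{in }C^k([t_0,T']\times Q').
\end{equation}

If $T_*\ge T$, then \eqref{muexp} and $\Gamma_q(0)=-1$ give $\mu(T,0)<0$, which is impossible. So $T'=T_*$. At a zero of $\mu(T_*,\cdot)$ we have $cs\le\bar\mu(T_*,z)\le C\eta$, and hence $s\le C\eta$.

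Now evaluate \eqref{muexp} at $T_*=T-s$ and expand about $T$. The additional error is $O(\eta^2h^{-k-1})=O(\eta^{4/3})$ in $C^k$. Since $\eta^{1/3}\le h$, this yields \eqref{shapeeq} and \eqref{others}. Continuity in $q$ follows from Proposition \ref{stab}(4).
\end{proof}

\subsection{Choice of the parameters}
\begin{lemma}\label{tune}
For small $h$ there is a $q\in\mathcal M$ for which $v$ has exactly one singular point, located at $z=0$, and
\begin{equation}\label{final}
\mu(T_*,z)=\bar\mu(T,z)+\eta\,\kappa(z)\big(\Gamma_q^h(y/h,x')-\Gamma^h_q(0)\big).
\end{equation}
The Taylor series of $\Gamma_q^h-\Gamma_q^h(0)$ at $0$ is $p$ plus monomials of weight greater than $1$.
\end{lemma}
\begin{proof}
Let $\pi$ extract the part of a Taylor series at $0$ that lies in $\mathcal M$. By \eqref{Gamma} and \eqref{shapeeq}, the continuous map $q\mapsto p+q-\pi\Gamma_q^h$ has size $O(h)$. By Brouwer's theorem it has a fixed point $q=O(h)$. For this $q$ we have $\pi\Gamma_q^h=p$ and $\|\Gamma_q^h-\Gamma_0\|_{C^k}\le Ch$.

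Near $0$, every monomial of weight at least $1$ is bounded by $Cp(Z)$, and so is $|Z|^k$. Hence $\Gamma_q^h-\Gamma_q^h(0)\ge(1-Ch)p$ in a fixed neighbourhood of $0$. Outside that neighbourhood, $\Gamma_0\ge-1+c$. Thus $\Gamma_q^h$ has a strict global minimum at $0$, of value $-1+O(h)$.

Since $\mu(T_*,0)\ge0$, \eqref{shapeeq} gives $s\ge\eta/2$. By \eqref{others}, $\mu(T_*,\cdot)$ has no zero in the inner boxes of the other charts. It therefore has a zero in the inner box of the chart at $x_*$. Such a zero minimizes $\bar\mu(T,z)/\kappa(z)+\eta\Gamma_q^h(y/h,x')$, and the only minimizer is $z=0$. Hence $s=-\eta\Gamma_q^h(0)$, which is \eqref{final}.
\end{proof}

\section{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:open}]
Any point can be made the centre of a chart of the atlas, so \eqref{smooth} gives the smoothness in (1). The upper bound on $\nabla v$ is Proposition \ref{stab}(2). At a zero $z_*$ of $\mu(T,\cdot)$ we have $V_y\ne0$ and $\mu(t,z_*)\le C(T-t)$, which gives the lower bound.

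For (2), take $v$ as in Proposition \ref{stab}. The inner boxes supply a chart at every point at time $T_*$. Where $\mu=0$, \eqref{mu} gives $w'V_y=-1$ and \eqref{speed} gives $X_t=\lambda(V,\nu)$. So conditions (b) and (c) hold. The far-field condition follows from the uniform bounds in the flat charts.

For (3), let $\Upsilon$ be an integral curve of $r(\cdot,e_1)$, parametrized so that $\lambda(\Upsilon(\ell),e_1)=\ell$. The simple wave with data $\Upsilon(\ell_0(x_1))$ is given by
\begin{equation}\label{simple}
X=y+t\ell_0(y),\qquad V=\Upsilon(\ell_0(y)),\qquad T=-1/\min\ell_0'.
\end{equation}
Where $\mu=1+t\ell_0'$ vanishes, $V_y\ne0$ and $X_t=\lambda(V,e_1)$. So \eqref{simple} provides a chart at every point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $\bar v$ form a non-degenerate point shock. The change of variable in Lemma \ref{normal} preserves the positivity of the Hessian of $\bar\mu(T,\cdot)$ at its zero. The atlas has only one singular chart. For nearby data, $\mu(T_*,\cdot)$ is $C^2$-close to $\bar\mu(T,\cdot)$, so its zeros lie in a small ball on which its Hessian is positive definite. Being non-negative, it has exactly one zero. This proves openness.

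For density, take any $\bar v_0\in\mathcal S$ and any large $N$. Apply Lemma \ref{tune} with $p=|Z|^2$ and $M>N$ large. The Hessian of $\bar\mu(T,\cdot)$ at $0$ is non-negative. By \eqref{final}, the Hessian of $\mu(T_*,\cdot)$ at $0$ is therefore positive definite. So $v$ forms a non-degenerate point shock, and $v_0\to\bar v_0$ in $H^N$ as $h\to0$.
\end{proof}

\subsection{H\"older regularity and convergence to the profile}
\begin{proof}[Proof of Theorem \ref{thm:desc}]
By \eqref{mut}, $V_y(T,0)=-r_*$. Also $\mu(t,0)=\tau+O(\tau^2)$ and $\nabla v=V_y\otimes\nu/\mu+O(1)$. Together with $(\partial_j+X_j\partial_1)v=\partial_jV$, this proves (1).

Near $(T,0)$ we have $\mu(t,z)\ge\mu(T,z)\ge cy^{2n_1}$. Let $x$ and $\tilde x$ be the images of $z$ and $\tilde z$ at time $t$. Then
$$c|y-\tilde y|^{2n_1+1}\le|X(t,y,x')-X(t,\tilde y,x')|\le C|x-\tilde x|.$$
Since $V$ is Lipschitz, the H\"older bound follows. On the line $x'=0$ at time $T$ we have $|x_1|\sim|y|^{2n_1+1}$ and $|v-v(T,0)|\sim|y|$. So the exponent is optimal.

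For (3), put $\epsilon=\tau^{1/n_0}$ and $y=\tau^{a_1}\theta$. All the scaling factors are integer powers of $\epsilon$. By the definition of type, $\mu/\tau$ is a smooth function of $(\epsilon,\theta,Y')$ up to $\epsilon=0$, where it equals $1+p(\theta,Y')$. Integrating in $y$ gives
$$Y_1=\theta+\int_0^\theta p(\theta',Y')\,d\theta'+O(\epsilon),$$
with a smooth remainder. By \eqref{Wp} and the implicit function theorem, $\theta=-W_p(Y)+O(\epsilon)$ in $C^k$ on compact sets. Finally,
$$\tau^{-a_1}\big(V(t,y,x')-V(t,0,x')\big)=-\theta r_*+O(\epsilon)$$
in the same sense.
\end{proof}

\subsection{Degenerate shocks}
\begin{proof}[Proof of Theorem \ref{thm:all}(1) and (3)]
Let $\bar v$ be a simple wave \eqref{simple} for which $\ell_0'$ attains its minimum on a whole interval. Take $z=0$ in the interior of the corresponding fibre. Then $\bar\mu(T,\cdot)$ vanishes near $0$. By Lemma \ref{tune}, the Taylor series of $\mu(T_*,\cdot)$ at $0$ is $\eta\kappa(0)p(y/h,x')$ plus terms of higher weight. By quasi-homogeneity, this leading term is $p$ up to a dilation of each variable. This proves (1) on $\mathbb T^d$.

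To pass to $\R^d$, denote this solution by $v$, its lifespan by $T$, and its singular point by $0$. It is continuous up to $T$ and smooth away from $0$. Put $v_*=v(T,0)$. For a small $R$, take $\chi\in C_c^\infty(\{R/2<|x|<4R\})$ with $\chi=1$ for $R\le|x|\le3R$. Let $\hat v$ be the solution on $\R^d$ with
$$\hat v(T-\varepsilon)=v_*+\chi\,\big(v(T-\varepsilon)-v_*\big).$$
These data are bounded in every Sobolev norm, uniformly in $\varepsilon$. For small $\varepsilon$, $\hat v$ is therefore smooth up to time $T$. By finite speed of propagation, it agrees with $v$ near $|x|=2R$. Gluing $v$ for $|x|\le2R$ to $\hat v$ for $|x|\ge2R$ gives the required solution, with initial time $T-\varepsilon$. Its initial gradient is comparable to $1/\varepsilon$ by Theorem \ref{thm:open}(1).

For (3), take the same $\bar v$ and $p=\theta^{2n}+|x'|^2$. Let $\mathcal M_<$ be the span of the monomials with weight in $(0,1)$, and let $\pi_<$ be the corresponding projection. These monomials are $\theta^i$ for $1\le i\le2n-1$, and $\theta^ix_j$ for $0\le i\le n-1$ and $2\le j\le d$. The $d$ first derivatives of $p$ are linearly independent elements of $\mathcal M_<$. A complement $\mathcal Q$ of their span has dimension
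$$2n-1+n(d-1)-d=(n-1)(d+1).$$

Fix a small $h$, and consider the data $v^h(t_0)$ for $q$ in the unit ball of $\mathcal Q$. By Proposition \ref{stab}(4) and compactness, \eqref{shapeeq} and \eqref{others} remain true, with $2C$ in place of $C$, if we add any sufficiently small smooth function to these data.

For small $Z_0\in\R^d$, consider the continuous map
$$(Z_0,q)\longmapsto\pi_<\big[\Gamma_q^h(Z_0+\cdot)\big].$$
It is uniformly $O(h)$-close to the polynomial map $\pi_<[(p+q)(Z_0+\cdot)]$. The latter vanishes at the origin, and its differential there is the isomorphism $(Z_0,q)\mapsto Z_0\cdot\nabla p+q$. By Brouwer's theorem, the first map has a zero with $|Z_0|+|q|=O(h)$.

At this zero, the Taylor series of $\Gamma_q^h(Z_0+\cdot)-\Gamma_q^h(Z_0)$ begins with a type $\tilde p=p+O(h)$ that has the same weights as $p$. The function $\bar\mu(T,\cdot)$ vanishes near the corresponding point $z$. The last two paragraphs of the proof of Lemma \ref{tune}, centred at $Z_0$, now give a point shock of type $\tilde p$, up to dilations.
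\end{proof}

\subsection{Discussion of the vorticity}
For the Euler equations, \eqref{pol} shows that the velocity part of $V_y$ is parallel to $\nu$ up to $O(\mu)$. Since $\nabla v=V_y\otimes\nu/\mu+O(1)$, the vorticity is bounded in every regular shock. It need not be small.

\begin{proof}[Proof of Theorem \ref{thm:all}(2)]
In the simple wave \eqref{simple}, the mass coordinate $\mathfrak m$ is defined by
$$d\mathfrak m=\rho\mu\,dy+\rho(X_t-u_1)\,dt.$$
It is smooth in $(t,y)$ and constant on the fibre. Replace $u_2$ by $\Theta(\mathfrak m)$, where $\Theta$ is smooth and has the total mass as a period. The result still solves \eqref{eulersym} and forms a regular shock with the same $\mu$. Its specific vorticity is $\Theta'(\mathfrak m)$.

Choose $\Theta'$ equal to the prescribed number near the value of $\mathfrak m$ on the fibre. Use this solution as $\bar v$ above, with $\delta$ small. The particles that arrive near the singular point of $v$ lie within $C\delta$ of $x_*$ at time $t_0$. There $\zeta(t_0)$ converges uniformly to the prescribed number as $h\to0$. Since $\zeta$ is transported, the claim follows. The passage to $\R^2$ does not change the solution near the singular point.
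\end{proof}

\appendix
\section{Interpolation}
Let $\mathsf D\subset\R^{d+1}$ be a convex domain of diameter at most $1/\varrho$ that contains a ball of radius $\varrho$. Stein's extension operator \cite{Stein} is bounded simultaneously on $L^2$, $L^\infty$ and the Sobolev spaces over them. Its norms depend only on $\varrho$, $d$ and the order. The Gagliardo--Nirenberg inequalities \cite{Nir} therefore hold on $\mathsf D$ with uniform constants. We use two consequences.

First, if $|\beta_1|+\dots+|\beta_i|\le N$, then
\begin{equation}\label{A1}
\|\partial^{\beta_1}\Psi\cdots\partial^{\beta_i}\Psi\|_{L^2(\mathsf D)}\le C\|\Psi\|_{L^\infty(\mathsf D)}^{i-1}\|\Psi\|_{H^N(\mathsf D)}.
\end{equation}
Second, for every $k$ and every $\theta\in(0,1)$ there is an $l$ such that
\begin{equation}\label{A2}
\|\Psi\|_{C^k(\mathsf D)}\le C\|\Psi\|_{L^2(\mathsf D)}^{\theta}\|\Psi\|_{C^l(\mathsf D)}^{1-\theta}.
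\end{equation}

\begin{thebibliography}{99}
\bibitem{AS1} L. Abbrescia and J. Speck. The emergence of the singular boundary from the crease in 3D compressible Euler flow. arXiv:2207.07107.
\bibitem{AS2} L. Abbrescia and J. Speck. The emergence of the Cauchy horizon from the crease for 3D compressible Euler flow. arXiv:2609.03101.
\bibitem{Al89} S. Alinhac. Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. \emph{Comm. Partial Differential Equations}, 14:173--230, 1989.
\bibitem{Al95} S. Alinhac. Explosion g\'eom\'etrique pour des syst\`emes quasi-lin\'eaires. \emph{Amer. J. Math.}, 117:987--1017, 1995.
\bibitem{Al99} S. Alinhac. Blowup of small data solutions for a quasilinear wave equation in two space dimensions. \emph{Ann. of Math.}, 149:97--127, 1999.
\bibitem{ACY} X. An, H. Chen, and S. Yin. Low regularity ill-posedness and shock formation for 3D ideal compressible MHD. arXiv:2110.10647.
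\bibitem{ACG} J. Anderson, S. Chaturvedi, and C. Graham. Shock formation in 1D conservation laws I: Inviscid structure. arXiv:2506.17148.
\bibitem{BI} T. Buckmaster and S. Iyer. Formation of unstable shocks for 2D isentropic compressible Euler. \emph{Comm. Math. Phys.}, 389:197--271, 2022.
\bibitem{BSV2} T. Buckmaster, S. Shkoller, and V. Vicol. Formation of shocks for 2D isentropic compressible Euler. \emph{Comm. Pure Appl. Math.}, 75:2069--2120, 2022.
\bibitem{BSV3} T. Buckmaster, S. Shkoller, and V. Vicol. Formation of point shocks for 3D compressible Euler. arXiv:1912.04429.
\bibitem{BSV4} T. Buckmaster, S. Shkoller, and V. Vicol. Shock formation and vorticity creation for 3d Euler. arXiv:2006.14789.
\bibitem{CHS} G. Chen, Y. Hu, and Y. Shen. Structurally stable singularities and Lipschitz stable optimal transport metrics for the compressible Euler equations. arXiv:2609.13943.
\bibitem{Chr} D. Christodoulou. \emph{The formation of shocks in 3-dimensional fluids}. EMS, Z\"urich, 2007.
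\bibitem{CM} D. Christodoulou and S. Miao. \emph{Compressible flow and Euler's equations}. International Press, 2014.
\bibitem{CGM} C. Collot, T.-E. Ghoul, and N. Masmoudi. Singularity formation for Burgers' equation with transverse viscosity. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 55:1047--1133, 2022.
\bibitem{FM} J. Francheteau and G. M\'etivier. Existence de chocs faibles pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. \emph{Ast\'erisque}, 268, 2000.
\bibitem{John} F. John. Formation of singularities in one-dimensional nonlinear wave propagation. \emph{Comm. Pure Appl. Math.}, 27:377--405, 1974.
\bibitem{Kato} T. Kato. The Cauchy problem for quasi-linear symmetric hyperbolic systems. \emph{Arch. Rational Mech. Anal.}, 58:181--205, 1975.
\bibitem{KWYY} S. Klainerman, Q. Wang, S. Yang, and P. Yu. Inevitable shock formation for 3-D compressible Euler flows. arXiv:2608.09843.
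\bibitem{Lax} P. D. Lax. Asymptotic solutions of oscillatory initial value problems. \emph{Duke Math. J.}, 24:627--646, 1957.
\bibitem{LS2} J. Luk and J. Speck. Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity. \emph{Invent. Math.}, 214:1--169, 2018.
\bibitem{LS3} J. Luk and J. Speck. The stability of simple plane-symmetric shock formation for 3D compressible Euler flow with vorticity and entropy. arXiv:2107.03426.
\bibitem{Maj} A. Majda. \emph{Compressible fluid flow and systems of conservation laws in several space variables}. Springer, 1984.
\bibitem{MT} A. Majda and E. Thomann. Multi-dimensional shock fronts for second order wave equations. \emph{Comm. Partial Differential Equations}, 12:777--828, 1987.
\bibitem{NSV} I. Neal, S. Shkoller, and V. Vicol. Gradient catastrophes and an infinite hierarchy of H\"older cusp-singularities for 1D Euler. arXiv:2412.21040.
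\bibitem{Nir} L. Nirenberg. On elliptic partial differential equations. \emph{Ann. Scuola Norm. Sup. Pisa}, 13:115--162, 1959.
\bibitem{SV} S. Shkoller and V. Vicol. The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions. arXiv:2310.08564.
\bibitem{Sid} T. C. Sideris. Formation of singularities in three-dimensional compressible fluids. \emph{Comm. Math. Phys.}, 101:475--485, 1985.
\bibitem{Sp1} J. Speck. Shock formation for 2D quasilinear wave systems featuring multiple speeds: Blowup for the fastest wave, with non-trivial interactions up to the singularity. arXiv:1701.06728.
\bibitem{Sp2} J. Speck. Multidimensional nonlinear geometric optics for transport operators with applications to stable shock formation. arXiv:1709.04509.
\bibitem{Stein} E. M. Stein. \emph{Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.
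\bibitem{Su} W. Su. Shock formation for 2D isentropic Euler equations with self-similar variables. arXiv preprint, February 2023.
\end{thebibliography}

\end{document}
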